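\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{mthm}[dfn]{Main Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{sublem}[dfn]{Sublemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cons}[dfn]{Consequence}
\newtheorem{ques}[dfn]{Question}
\newtheorem{app}[dfn]{Application}
\newtheorem{ass}[dfn]{Assumption}
\newtheorem{add}[dfn]{Addendum}

\def\proof{\par\medskip\noindent{\it Proof: }}
\def\qed{\hfill$\square$\par\medskip}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\RP{\mathbb RP}
\def\ga{\gamma}
\def\eps{\epsilon}
\def\D{\partial}
\def\<{\langle}
\def\>{\rangle}
\def\pr{\operatorname{pr}}
\def\Eu{\operatorname{Eu}}

\begin{document}
\title{Rank rigidity without isometries:\\
smooth counterexamples and an analytic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
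\maketitle

\noindent
{\bf Abstract.}
We consider Hadamard manifolds of higher rank and assume nothing about their
isometry groups. We show that the Rank Rigidity Theorem fails in this
generality: for all $2\le k\le n-3$ there is a smooth Hadamard manifold of
dimension $n$ and rank $k$ with bounded curvature and holonomy group $SO(n)$.
On the other hand, we prove that a real analytic Hadamard manifold of
dimension $n$ and rank $k\ge2$ is a product or a symmetric space as soon as $k$
exceeds the Radon--Hurwitz number of $n-k$. In particular, in dimension five
rank rigidity is true for all analytic metrics and false for smooth ones.

\tableofcontents

\section{Introduction}

\subsection{The question, its background and the results}

A Hadamard manifold is a complete simply connected Riemannian manifold of
nonpositive sectional curvature. A $k$-{\em flat} in it is an isometrically
embedded copy of $\R^k$. The {\em rank} of the manifold is the largest $k$ such
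that every complete geodesic lies in a $k$-flat.\footnote{Equivalently, it is
the minimal dimension of the space of parallel Jacobi fields along a geodesic,
see \cite{BBE}. We do not use this equivalence. For our examples we compute
both numbers.}
Rank at least two is a very restrictive condition, and it is met by two obvious
classes of manifolds: Riemannian products, and symmetric spaces of noncompact
type and higher rank.

The Rank Rigidity Theorem says that there are no others, provided that the
isometry group is large. Ballmann \cite{Ba85} and Burns and Spatzier
\cite{BuSp}, building on \cite{BBE}, proved it for manifolds of bounded
curvature with a quotient of finite volume. Eberlein and Heber \cite{EH}
weakened the hypothesis to the duality condition, which asks that the geodesic
flow be nonwandering modulo isometries. Heber \cite{Heber} treated homogeneous
manifolds, and Watkins \cite{Watkins} extended the theorem of Eberlein and Heber
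to manifolds without focal points. In all of these results the isometries are
used in an essential way, although they appear neither in the notion of rank nor
in the conclusion. This leaves the following question, which to our knowledge
has been open since 1985.

\begin{ques}
\label{question}
Is every irreducible Hadamard manifold of rank at least two a symmetric space?
\end{ques}

The answer is no.

\begin{mthm}
\label{smooth}
Let $2\le k\le n-3$. There is a smooth Hadamard manifold $M$ of dimension $n$
and rank $k$ which has bounded curvature and holonomy group $SO(n)$. In
particular, $M$ is irreducible and not symmetric. Moreover, $M$ covers a
manifold which retracts onto a compact totally convex submanifold.
\end{mthm}

So the finite volume hypothesis cannot be dropped, and it cannot even be
replaced by the existence of a compact convex core. The examples are
elementary. Counterexamples were known for several neighbouring problems:
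in nonnegative curvature \cite{SS}, for hyperbolic rank \cite{Connell}, and for
piecewise Euclidean complexes \cite{BB}. In dimension three the answer to
\ref{question} is yes, even without a curvature condition \cite{BeSch}.

The manifolds of \ref{smooth} are glued from pieces and are not real analytic.
Our second result shows that this is unavoidable in many cases. Write a positive
integer as $m=2^{4a+b}\cdot(\mbox{odd})$ with $0\le b\le3$, and let
$\rho(m)=8a+2^b$ be its Radon--Hurwitz number.

\begin{mthm}
\label{analytic}
Let $M$ be a real analytic Hadamard manifold of dimension $n$ and rank $k$,
where $2\le k<n$. If $k>\rho(n-k)$, then $M$ is a nontrivial Riemannian product
or a symmetric space.
\end{mthm}

There is no assumption here on isometries, on curvature bounds or on the
boundary at infinity. The rigidity theorems without a large isometry group that
we know of all restrict the boundary. Leeb \cite{Leeb} assumes that the Tits
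boundary is a building, and Stadler \cite{Stadler} assumes that it has dimension
$k-1$ and that there is a periodic $k$-flat.

The numerical condition in \ref{analytic} serves only to exclude one geometric
configuration. Call a flat $F$ {\em isolated} if every geodesic of $M$ which is
parallel to a line in $F$ is itself contained in $F$.

\begin{add}
\label{addendum}
A real analytic Hadamard manifold of rank $k\ge2$ which contains no isolated
$k$-flat is a nontrivial Riemannian product or a symmetric space.
\end{add}

\begin{app}
\label{application}
Let $M$ be a Hadamard manifold of dimension $n$ and rank $k\ge2$ which is real
analytic, for instance Einstein. Then $M$ is a nontrivial product or a symmetric
space in each of the following cases:
$n-k$ is odd; $k>n/2$; $n=2^j+1$ for some $j\geq1$.
\end{app}

Thus for every $n\ge5$, rank $n-3$ forces rigidity for analytic metrics and does
not force it for smooth ones. We do not decide \ref{question} for analytic
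metrics with $k\le\rho(n-k)$, nor for smooth metrics in dimension four.

\subsection{A tour of the argument}

Our use of parallel sets has a precedent in the method of Leeb \cite[section 3]{Leeb} for spaces
which may have no isometries at all. He considers the parallel sets of singular
geodesics, splits them into a Euclidean factor and a cross section, and shows
that the cores of different cross sections are canonically identified. The
holonomy generated by these identifications takes the place of the missing
isometry group.

In \cite{Leeb} the identifications are supplied by a building at infinity,
through geodesics which are asymptotic. We have no building, and our argument is
infinitesimal. Parallel sets are totally geodesic, so {\em
neighbouring} parallel sets are isometric to first order, and this
identification respects their Euclidean factors (\ref{transport}). If a parallel
set contains a maximal flat properly, then its Euclidean factor is a proper
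subspace of the flat, which plays the role of a wall. We find that the angle
between a vector and this wall does not change under parallel transport.

\medskip
{\em On the proof of \ref{analytic}.}
There are two cases. If every $k$-flat contains a geodesic with a larger
parallel set, then analyticity allows us to choose these parallel sets in a
smooth family. The angle with their walls is then a local first integral of the
Levi-Civita connection, so the holonomy group is not transitive. We conclude by
the theorem of Berger and Simons, as Ballmann does in \cite{Ba85}. No recurrence
is needed. If some $k$-flat is isolated, then the flats through one of its points
fibre an open subset of the unit sphere by great spheres. The solution of the
vector field problem by Adams then gives $k\le\rho(n-k)$. Radon--Hurwitz numbers
were used in this way by Ferus \cite{Ferus} for totally geodesic foliations.

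\medskip
{\em On the proof of \ref{smooth}.}
For smooth metrics a local first integral need not extend, so one can try to
assemble a manifold from parallel sets whose Euclidean factors do not match. We
take a surface with several ends and multiply it by a torus. In each end we let
different circles of the torus expand. Convexity prevents a geodesic from
visiting more than two ends, so every geodesic stays in a parallel set with a
Euclidean factor. However, no direction is Euclidean in all of the ends. The
ingredients are the warped products of Bishop and O'Neill \cite{BO} and gluing
along flat tori, as for graph manifolds \cite{Gromov}.

\medskip
Section \ref{prelim} contains basic facts about parallel sets and the results
which we quote. Section \ref{holonomy} treats the transport of Euclidean
factors. We prove \ref{analytic}, \ref{addendum} and \ref{application} in
section \ref{secanalytic}. Section \ref{secsmooth}, which is independent of the
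others, contains the proof of \ref{smooth}.

\section{Preliminaries}
\label{prelim}

\subsection{Parallel sets in analytic Hadamard manifolds}

In this subsection and the next, $M$ is a real analytic Hadamard manifold. For
$0\ne v\in T_pM$ let $\ga_v$ be the geodesic with initial velocity $v$. Its {\em
parallel set} $P(v)$ is the union of all geodesics at bounded distance from
$\ga_v$. It is closed and convex, and it splits isometrically as
$\R\times CS(v)$, the lines $\R\times\{point\}$ being the geodesics parallel to
$\ga_v$ \cite[II.2.14]{BH}. Since $M$ is analytic, $P(v)$ has no boundary: it is
a complete totally geodesic submanifold \cite[\S2]{BGS}.

For $v\in T_pM$ put
\[ \Pi(v)=\{w\in T_pM:\ d(\exp_pv,\exp_pw)=|v-w|\}. \]
The relation $w\in\Pi(v)$ is symmetric in $v$ and $w$, and $\Pi(0)=T_pM$. The
function $d^2$ is analytic on $M\times M$, so the relation is the zero set of an
analytic function on $TM\oplus TM$. In particular it is closed.

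\begin{lem}
\label{tangent}
For $v\ne0$ we have $\Pi(v)=T_pP(v)$.
\end{lem}
\proof
Both sides contain $\R v$, so let $v$ and $w$ span a plane $E$. If
$w\in T_pP(v)$, then $\exp_pE$ is a flat by the splitting of $P(v)$, and hence
$w\in\Pi(v)$. Conversely, let $w\in\Pi(v)$. The triangle with vertices
$p,\exp_pv,\exp_pw$ has the same angle at $p$ as its comparison triangle, so it
spans a flat triangle \cite[II.2.9]{BH}. This means that $\exp_p$ preserves
distances on the convex hull of $0,v,w$. The analytic function
$d^2(\exp_pa,\exp_pb)-|a-b|^2$ on $E\times E$ therefore vanishes on an open set,
and hence everywhere. So $\exp_pE$ is a flat containing $\ga_v$, and it lies in
$P(v)$.
\qed

\subsection{Regular vectors}

Since the relation $w\in\Pi(v)$ is closed, the function $\dim\Pi(v)$ is upper
semicontinuous. It is therefore locally constant on an open dense subset of
$TM\setminus0$. The following lemma is a version of a result in \cite{BBE}.

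\begin{lem}
\label{flat}
If $\dim\Pi$ is constant near $v\neq0$, then $P(v)$ is a flat.
\end{lem}
\proof
Let $p$ be the foot point of $v$ and $P=P(v)$. We claim that $P(w)\subseteq P$
for all $w\in T_pP$ close to $v$. Otherwise there are $w_j\to v$ in $T_pP$ and
$u_j\to0$ in $\Pi(w_j)\setminus T_pP$. Let $c_j$ be the geodesic through
$\exp_pu_j$ parallel to $\ga_{w_j}$. The distance from $P$ is convex and bounded
along $c_j$, hence constant, and it is positive. So $c_j$ and its projection
$c_j'$ to $P$ bound a flat strip \cite[II.2.12]{BH}. This gives a unit vector
$\nu_j\in\Pi(\dot c_j'(0))$ which is orthogonal to $P$. Since
$\dot c_j'(0)\to v$, a subsequence of $(\nu_j)$ converges to a unit vector in
$\Pi(v)=T_pP$ orthogonal to $P$. This is absurd, and the claim follows.

Comparing dimensions, we get $P(w)=P$ for all $w\in T_pP$ close to $v$. Each of
these vectors extends to a parallel vector field on $P$. They span $T_pP$, so
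$P$ is flat.
\qed

Limits of flats are flats. Hence \ref{flat} shows that the rank $k$ of $M$ is
the minimum of $\dim\Pi(v)$ over $v\ne0$. We call $v\ne0$ {\em regular} if
$\dim\Pi(v)=k$ and {\em singular} otherwise.

\begin{cons}
\label{regular}
The regular vectors form a nonempty open set, on which $\Pi$ is continuous. If
$v$ is regular, then $P(v)$ is a $k$-flat and $\Pi(v)\subseteq\Pi(x)$ for all
$x\in\Pi(v)$. Equality holds if $x$ is regular.
\end{cons}

A $k$-flat is isolated if and only if all its nonzero tangent vectors at one
point are regular, because parallel geodesics have the same parallel set.

\subsection{Results quoted from elsewhere}

A set or map is called {\em definable} if it is definable in the o-minimal
structure $\R_{an}$. This structure contains the semialgebraic sets and the
graphs of analytic functions restricted to compact cubes, and it is closed under
Boolean operations and projections.

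\begin{thm}[cf.\ {\cite[\S4]{DM}}]
\label{definable}
For every definable set $A\subseteq\R^a\times\R^b$ there is a definable map
which selects a point in each nonempty fibre of $A\to\R^a$. Every definable map
on a nonempty open subset of $\R^a$ is analytic on a nonempty open subset.
\end{thm}

\begin{thm}
\label{berger}
Let $M$ be a complete simply connected Riemannian manifold of dimension at least
two, and let $p\in M$.

1.\ {\rm \cite[II.10.8 and III.9.2]{KN}} If $M$ is real analytic, then the Lie
algebra of its holonomy group at $p$ is spanned by the endomorphisms
$(\nabla^jR)(X,Y;Z_1,\dots,Z_j)$ of $T_pM$, $j\ge0$.

2.\ {\rm (de Rham, Berger \cite{Berger}, Simons \cite{Simons})} If the holonomy
group is not transitive on the unit sphere of $T_pM$, then $M$ is a nontrivial
Riemannian product or a symmetric space.
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{Adams}}]
\label{adams}
For $m\ge1$ there is no continuous map
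$\RP^{m+\rho(m)}/\RP^{m-1}\to S^m$ whose restriction to
$\RP^m/\RP^{m-1}=S^m$ has degree one.
\end{thm}

\section{Holonomy}
\label{holonomy}

Let $M$ be a Hadamard manifold, $P\subseteq M$ a complete totally geodesic
submanifold and $p\in P$. We denote by $\Eu_p(P)\subseteq T_pP$ the space of
values at $p$ of the parallel vector fields of $P$. It is the tangent space of
the Euclidean de Rham factor of $P$. The next lemma says that, when $P$ moves,
its Euclidean factor does not turn inside $P$.

\begin{lem}[Transport of Euclidean factors]
\label{transport}
Let $s\mapsto p_s$ be a smooth curve in $M$, and let $Q_s\subseteq T_{p_s}M$ be
a smooth family of subspaces such that each $P_s=\exp_{p_s}Q_s$ is totally
geodesic. Let $e_s\in\Eu_{p_s}(P_s)$ depend smoothly on $s$. Then the orthogonal
projection of $\nabla_se$ to $Q_s$ lies in $\Eu_{p_s}(P_s)$.
\end{lem}
\proof
It suffices to consider $s=0$. Choose a smooth family of linear isomorphisms
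$L_s:Q_0\to Q_s$ with $L_0=id$, and define diffeomorphisms
\[ \phi_s=\exp_{p_s}\circ L_s\circ\exp_{p_0}^{-1}:P_0\to P_s. \]
Let $E(s,q)$ be the value at $\phi_s(q)$ of the parallel field on $P_s$ which
extends $e_s$. It is obtained from $e_s$ by parallel transport along a radial
geodesic, so $E$ is a smooth vector field along $\phi$. Since $P_s$ is totally
geodesic, $\nabla_aE=0$ for all $s$ and all $a\in TP_0$.

Put $V=\D_s\phi$ and $\dot E=\nabla_sE$, both at $s=0$. Commuting derivatives
gives $\nabla_a\dot E=R(a,V)E$. Hence, for vectors $a,b$ tangent to $P_0$,
\[ \<\nabla_a\dot E,b\>=\<R(a,V)E,b\>=\<R(E,b)a,V\>. \]
The vector $R(E,b)a$ is tangent to $P_0$, because $P_0$ is totally geodesic. For
every $c$ tangent to $P_0$ we have $\<R(E,b)a,c\>=\<R(a,c)E,b\>=0$, because $E$
is parallel along $P_0$. So $R(E,b)a=0$, and $\nabla_a\dot E$ is normal to
$P_0$. The tangent and normal bundles of $P_0$ are parallel along $P_0$, so the
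tangential part of $\dot E$ is a parallel vector field on $P_0$. Its value at
$p_0$ is the projection of $\nabla_se$.
\qed

We apply this to a family of submanifolds whose tangent vectors fill an open
subset of the unit tangent bundle $SM$.

\begin{ass}
\label{family}
$U\subseteq SM$ is open. To each $v\in U$, with foot point $p$, are assigned
subspaces $W_v\subseteq Q_v\subseteq T_pM$ which depend smoothly on $v$. They
satisfy $v\in Q_v$, the submanifold $\exp_pQ_v$ is totally geodesic, and
$W_v=\Eu_p(\exp_pQ_v)$.
\end{ass}

Let $\pr_v$ be the orthogonal projection to $W_v$, and define
\[ h:U\to[0,1],\qquad h(v)=|\pr_vv|^2. \]

\begin{prop}
\label{integral}
For every smooth curve $s\mapsto v_s$ in $U$,
\[ \frac{d}{ds}h(v_s)=2\<\pr_{v_s}v_s,\nabla_sv\>. \]
In particular, $h$ is constant along curves in $U$ which arise by parallel
transport.
\end{prop}
\proof
Choose a smooth orthonormal frame $e^1,\dots,e^l$ of $W_{v_s}$. Then
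$h=\sum_i\<v,e^i\>^2$, and
\[ \frac12\frac{dh}{ds}=\<\pr_vv,\nabla_sv\>+\sum_i\<v,e^i\>\<v,\nabla_se^i\>. \]
We have $v\in Q_v$, and by \ref{transport} the projection of $\nabla_se^i$ to
$Q_v$ lies in $W_v$. Hence the last sum equals
$\sum_{i,j}\<v,e^i\>\<v,e^j\>\<e^j,\nabla_se^i\>$. It vanishes because
$\<e^j,\nabla_se^i\>$ is skew in $i$ and $j$.
\qed

\begin{cons}
\label{nontransitive}
Suppose in addition that $M$ is real analytic and that $0<h(v)<1$ for some
$v\in U$. Then $M$ is a nontrivial Riemannian product or a symmetric space.
\end{cons}
\proof
For a vector field $X$ on $M$ let $X^{hor}$ be its horizontal lift to $SM$. For
a field $A$ of skew endomorphisms let $A^{ver}$ be the vertical vector field
$u\mapsto Au$ on $SM$. Then
\[ [X^{hor},Y^{hor}]=[X,Y]^{hor}-R(X,Y)^{ver},\qquad
   [X^{hor},A^{ver}]=(\nabla_XA)^{ver}. \]
By \ref{integral} all horizontal fields annihilate $h$. So the set of all $A$
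with $A^{ver}h\equiv0$ on $U$ contains the fields $R(X,Y)$ and is closed under
covariant differentiation. It is also a module over the smooth functions. By
induction it contains all fields $(\nabla^jR)(X,Y;Z_1,\dots,Z_j)$. In view of
\ref{berger}.1, $dh_v$ vanishes on the tangent space of the holonomy orbit of
$v$.

On the other hand, \ref{integral} shows that the gradient of $h$ along the unit
sphere at $v$ is $2(\pr_vv-h(v)v)$. Its squared length is $4h(v)(1-h(v))>0$. So
the holonomy group is not transitive, and \ref{berger}.2 applies.
\qed

\section{Analytic manifolds of higher rank}
\label{secanalytic}

\begin{ass}
$M$ is a real analytic Hadamard manifold of dimension $n$ and rank $k\ge2$.
\end{ass}

\subsection{Walls}

For $0\ne x\in T_pM$ we abbreviate $W(x)=\Eu_p(P(x))$. This space can be
expressed by the relation $\Pi$ alone.

\begin{lem}
\label{wall}
$W(x)=\{e\in\Pi(x):\ \Pi(x)\subseteq\Pi(e)\}$.
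\end{lem}
\proof
Let $0\ne e\in\Pi(x)$. If $e\in W(x)$, then $P(x)$ splits off a line in the
direction of $e$, and so $P(x)\subseteq P(e)$. Conversely, suppose that
$\Pi(x)\subseteq\Pi(e)$, that is, $P(x)\subseteq P(e)$. The vector $e$ extends
to a parallel field on $P(e)$. This field is tangent to the totally geodesic
submanifold $P(x)$ at $p$, and hence along all of $P(x)$. So $e\in W(x)$.
\qed

\begin{lem}
\label{position}
Let $v$ be regular and let $x\in\Pi(v)$ be singular. Then
\[ 0\ne W(x)\subseteq\Pi(v)\subseteq\Pi(x)\qquad\mbox{and}\qquad v\notin W(x). \]
\end{lem}
\proof
We have $x\in W(x)$, and $\Pi(v)\subseteq\Pi(x)$ by \ref{regular}. If
$e\in W(x)$, then $v\in\Pi(x)\subseteq\Pi(e)$ by \ref{wall}, and so
$e\in\Pi(v)$ by symmetry. Finally, $v\in W(x)$ would give
$\Pi(x)\subseteq\Pi(v)$, whereas $\dim\Pi(x)>k$.
\qed

\subsection{The case without isolated flats}

\begin{thm}
\label{noisolated}
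If $M$ contains no isolated $k$-flat, then $M$ is a nontrivial Riemannian
product or a symmetric space.
\end{thm}
\proof
By hypothesis, $\Pi(v)$ contains a singular vector for every regular $v$.

\begin{sublem}
There are a nonempty open set $U\subseteq SM$ of regular vectors and a choice of
singular vectors $x(v)\in\Pi(v)$, $v\in U$, such that
\[ Q_v=\Pi(x(v))\qquad\mbox{and}\qquad W_v=W(x(v)) \]
have constant dimensions and depend analytically on $v$.
\end{sublem}
\proof
Take a compact cube $B$ in an analytic chart around the foot point of a regular
vector. Identify $TM|_B$ with $B\times\R^n$ by an analytic orthonormal frame. On
bounded sets the relation $w\in\Pi(v)$ is given by one analytic equation. By
\ref{tangent} it is invariant under rescaling $v$ and $w$ separately. So it is
definable over $B$. We represent subspaces by the matrices of their orthogonal
projections. Then the map $\Pi$ and the sets of regular and of singular vectors
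are definable, and by \ref{wall} so is the map $W$. By \ref{definable} there is
a definable choice $v\mapsto x(v)$, and the definable maps $v\mapsto Q_v$ and
$v\mapsto W_v$ are analytic on a nonempty open set of regular unit vectors. We
take for $U$ a connected component of this set.
\qed

These data satisfy \ref{family}. By \ref{position} we have $h<1$ on $U$. In view
of \ref{nontransitive} it remains to find a vector in $U$ with $h>0$.

Let $v\in U$ and suppose that $h(v)=0$, that is, $v\perp W_v$. By \ref{position}
there is a unit vector $e\in W_v\subseteq\Pi(v)$. For small $s$ the vector
$v_s=\cos s\cdot v+\sin s\cdot e$ lies in $U$, and $\Pi(v_s)=\Pi(v)$ by
\ref{regular}. Again by \ref{position},
\[ W_{v_s}\subseteq\Pi(v)\subseteq Q_{v_s}. \]
So the derivative of any smooth section of $s\mapsto W_{v_s}$ lies in the fixed
subspace $\Pi(v)$, and hence in $Q_{v_s}$. By \ref{transport} it lies in
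$W_{v_s}$. This means that $W_{v_s}$ does not depend on $s$. Therefore
$h(v_s)=\sin^2s$, which is positive for small $s\ne0$.
\qed

\subsection{The case of an isolated flat}

\begin{prop}
\label{isolated}
If $k<n$ and $M$ contains an isolated $k$-flat, then $k\le\rho(n-k)$.
\end{prop}
\proof
Let $F$ be the flat and $p\in F$. Put $V=T_pF$, $N=V^{\perp}$ and
$m=\dim N=n-k$. We write $S(V)$ and $S(N)$ for the unit spheres. Every
$x\in S(V)$ is regular, with $\Pi(x)=V$. By \ref{regular} and compactness there
is $\eps>0$ with the following property. For all $x\in S(V)$ and $z\in S(N)$ the
vector $x+\eps z$ is regular, and $\Pi(x+\eps z)$ is the graph of a linear map
\[ T_{x,z}:V\to N. \]
This map depends continuously on $(x,z)$, and it satisfies $T_{x,z}x=\eps z$ and
$T_{-x,-z}=T_{x,z}$.

Fix $x_0\in S(V)$. If $T_{x,z}x_0$ were zero, then the regular vector $x_0$
would lie in $\Pi(x+\eps z)$. By \ref{regular} we would get
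$\Pi(x+\eps z)=\Pi(x_0)=V$, which is false. So
\[ \Psi:S(V)\times S(N)\to S(N),\qquad
   \Psi(x,z)=\frac{T_{x,z}x_0}{|T_{x,z}x_0|} \]
is well defined and continuous, with $\Psi(-x,-z)=\Psi(x,z)$ and
$\Psi(x_0,z)=z$. Define a map of the projective space of $V\oplus N$ to the
sphere $N\cup\{\infty\}$ by
\[ [x+tz]\mapsto t\,\Psi(x,z)\qquad(x\in S(V),\ z\in S(N),\ t\ge0), \]
and by sending the projective space of $N$ to $\infty$. This is a continuous map
\[ \RP^{m+k-1}/\RP^{m-1}\to S^m. \]
On the projective space of $\R x_0\oplus N$ it is given by $[x_0+y]\mapsto y$,
so it has degree one on $\RP^m/\RP^{m-1}$. If $k-1\ge\rho(m)$, its restriction
to $\RP^{m+\rho(m)}/\RP^{m-1}$ contradicts \ref{adams}.
\qed

\subsection{Proofs of \ref{analytic}, \ref{addendum} and \ref{application}}

Addendum \ref{addendum} is \ref{noisolated}. Theorem \ref{analytic} follows from
\ref{noisolated} and \ref{isolated}.

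We turn to \ref{application}. Einstein metrics are real analytic \cite{DK}. If
$k=n$, then $M$ is Euclidean space and hence a product. Otherwise we check that
$k>\rho(n-k)$. If $n-k$ is odd, then $\rho(n-k)=1$. If $k>n/2$, then
$\rho(n-k)\le n-k<k$. If $n=2^j+1$, then $n-k=2^j-(k-1)$ with $0<k-1<2^j$. So
$n-k$ and $k-1$ are divisible by the same powers of two, and
$\rho(n-k)=\rho(k-1)\le k-1$.
\qed

\section{Smooth manifolds of higher rank: Proof of \ref{smooth}}
\label{secsmooth}

Fix integers $2\le k\le n-3$.

\subsection{The construction}

Let $S_0$ be a sphere with $k+1\ge3$ holes. It carries a hyperbolic metric with
geodesic boundary. On a collar of each boundary circle this metric is
$dt^2+\cosh^2t\,d\sigma^2$, where $-\eps\le t\le0$ and $\eps<1$. We replace
$\cosh$ by a smooth positive function $\varphi$ on $[-\eps,\infty)$ which agrees
with $\cosh$ near $-\eps$, satisfies $\varphi''>0$ on $[-\eps,0)$ and is
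constant on $[0,\infty)$. The result is a complete surface
\[ (S,g_S)=S_0\cup C_1\cup\dots\cup C_{k+1}. \]
Its curvature is negative in the interior of $S_0$, and the ends $C_a$ are
disjoint flat half-cylinders. Let $t_a:S\to[0,\infty)$ be the coordinate $t$ on
$C_a$, extended by zero.

Define $f:\R\to[1,\infty)$ by
\[ f(t)=1\quad(t\le0),\qquad f(t)=1+e^{t-1/t}\quad(t>0). \]
This function is smooth. For $t>0$ we have $f'>0$ and
\[ f''=\bigl(1+t^{-2}+(t^{-2}-t^{-1})^2\bigr)\,e^{t-1/t}>0. \]
The quotients $f'/f$ and $f''/f$ are bounded.

Partition $\{1,\dots,n-2\}$ into nonempty sets $I_1,\dots,I_{k+1}$, where $I_1$
has $n-k-2$ elements and each of the others has one. On
$M_0=S\times\R^{n-2}/\Z^{n-2}$ we consider the smooth metric
\begin{equation}
\label{metric}
g=g_S+\sum_{a=1}^{k+1}f(t_a)^2\sum_{i\in I_a}d\theta_i^2 .
\end{equation}
Let $M=\tilde S\times\R^{n-2}$ be the universal cover. We lift the functions
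$t_a$ to $M$ and write $\D_i$ for $\D/\D\theta_i$. The {\em core} of $M$ is the
set $K=\tilde S_0\times\R^{n-2}$ where all $t_a$ vanish. The closures of the
components of $\{t_a>0\}$ are the {\em ends of type} $a$.

\begin{lem}
\label{hadamard}
$M$ is a Hadamard manifold of bounded curvature, and the functions $t_a$ are
convex on $M$.
\end{lem}
\proof
The metric $g$ is complete, because it dominates the product metric. The core is
the Riemannian product of $\tilde S_0$ and $\R^{n-2}$. An end of type $a$ is the
Riemannian product of a Euclidean space and the warped product
\[ H_a=\Bigl([0,\infty)\times\R^{I_a},\ dt^2+f(t)^2\sum_{i\in I_a}d\theta_i^2\Bigr). \]
The curvature operator of $H_a$ has the eigenvalues $-f''/f$, on the bivectors
$\D_t\wedge\D_i$, and $-(f'/f)^2$, on the bivectors $\D_i\wedge\D_j$ \cite{BO}.
So the sectional curvature of $H_a$ is bounded, and it is negative where $t>0$.
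This proves the first assertion.

Where $t_a$ is positive, it is smooth with Hessian
$ff'\sum_{i\in I_a}d\theta_i^2\ge0$. A continuous nonnegative function on $\R$
which is locally convex where it is positive is convex. So $t_a$ is convex along
every geodesic.
\qed

In particular $K$ is convex. Its quotient $S_0\times\R^{n-2}/\Z^{n-2}$ is a
compact totally convex submanifold onto which $M_0$ retracts. The boundary of
$K$ is totally geodesic.

\subsection{The rank}

\begin{prop}
\label{rankabove}
Every complete geodesic $\ga$ in $M$ lies in a $k$-flat.
\end{prop}
\proof
Let $J$ be the set of all $a$ such that $t_a$ is positive somewhere on $\ga$.
The function $\sum_at_a$ is convex and nonnegative along $\ga$. So the set of
times at which it is positive has at most two components. The open sets
$\{t_a>0\}$ are disjoint, and therefore each component is mapped into one of
them. Hence $|J|\le2$.

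The geodesic $\ga$ lies in
\[ M_J=\{t_a=0\mbox{ for all }a\notin J\}, \]
which is a closed convex set by \ref{hadamard}. On $M_J$ we have $f(t_a)=1$ for
$a\notin J$. So (\ref{metric}) shows that $M_J$ is a Riemannian product
$M_J'\times\R^l$, where $\R^l$ has the coordinates $\theta_i$ with $i\in I_a$
and $a\notin J$. Note that $l\ge k+1-|J|$. Let $\ga'$ be the projection of $\ga$
to $M_J'$. Then $\ga'(\R)\times\R^l$ is a flat in $M$ which contains $\ga$. If
$|J|\le1$, its dimension is at least $l\ge k$. If $|J|=2$, then $\ga'$ is not
constant, and the dimension is $l+1\ge k$.
\qed

\begin{prop}
\label{rankbelow}
There is a geodesic in $M$ along which the parallel Jacobi fields form a space
of dimension $k$. Hence $M$ has rank exactly $k$.
\end{prop}
\proof
Let $\ga$ be a geodesic through a point with $t_1>0$ and a point with $t_2>0$.
It passes from an end of type 1 through the core to an end of type 2. It meets
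$\D K$ transversally, because $\D K$ is totally geodesic.

Let $Y$ be a parallel Jacobi field along $\ga$, so that
$\<R(Y,\dot\ga)\dot\ga,Y\>=0$. In the core, the $\tilde S_0$-components of $Y$
and $\dot\ga$ are parallel fields, and the second one is nonzero. They are
linearly dependent, because the interior of $\tilde S_0$ is negatively curved.
After subtracting a constant multiple of $\dot\ga$ we may therefore assume that
$Y=\sum_iy_i\D_i$ in the core, with constants $y_i$.

Now let $a\in\{1,2\}$. In the end of type $a$, the $H_a$-components of $Y$ and
$\dot\ga$ are linearly dependent where $t_a>0$, because $H_a$ is negatively
curved there. By continuity they are also dependent at the point where $\ga$
meets $\D K$. At this point $\dot\ga$ has a nonzero $\D_t$-component and $Y$ has
none. So the $H_a$-component of $Y$ vanishes, that is, $y_i=0$ for $i\in I_a$.

Only the $k-1$ coefficients $y_i$ with $i\in I_3\cup\dots\cup I_{k+1}$ remain.
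So the space of parallel Jacobi fields along $\ga$ has dimension at most $k$.
A flat of dimension $l$ containing $\ga$ provides $l$ independent parallel
Jacobi fields. The proposition now follows from \ref{rankabove}.
\qed

\subsection{The holonomy group}

\begin{prop}
\label{son}
The holonomy group of $M$ is $SO(n)$.
\end{prop}
\proof
Fix a point $p$ in the interior of the core, and write
$T_pM=E\oplus\R^{n-2}$, where $E$ is tangent to $\tilde S_0$. We identify
$\mathfrak{so}(T_pM)$ with $\Lambda^2T_pM$. The holonomy algebra $\mathfrak h$
at $p$ contains the parallel transports to $p$ of all curvature endomorphisms.
The curvature at $p$ gives $\Lambda^2E\subseteq\mathfrak h$.

Let $i\in I_a$. At a point with $t_a>0$, the endomorphism $R(\D_t,\D_i)$ is a
nonzero multiple of $\D_t\wedge\D_i$. We transport it along a $t$-line to
$\D K$, and then inside the core to $p$. Along the $t$-line the fields $\D_t$
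and $\D_i/f$ are parallel. In the core, $\D_i$ and the tangent planes of
$\tilde S_0$ are parallel. Hence $u\wedge\D_i\in\mathfrak h$ for some unit
vector $u\in E$. Taking the bracket with $\Lambda^2E$, we get
$u\wedge\D_i\in\mathfrak h$ for all $u\in E$. This holds for every $i$, because
the sets $I_a$ cover $\{1,\dots,n-2\}$. Finally
$[u\wedge\D_i,u\wedge\D_j]=\pm\D_i\wedge\D_j$ for a unit vector $u\in E$ and
$i\ne j$. So $\mathfrak h=\mathfrak{so}(n)$.
\qed

\noindent
{\em Proof of \ref{smooth}:}
By \ref{hadamard}, \ref{rankbelow} and \ref{son}, $M$ is a Hadamard manifold of
bounded curvature and rank $k$ with holonomy group $SO(n)$. It covers $M_0$,
which has a compact totally convex core. Since the holonomy group is transitive
on the unit sphere, $M$ is not a product. It is not symmetric, because its
curvature tensor vanishes at the points of $\D K$ but not everywhere.
\qed

\begin{rem}
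{\rm
Over the core, the functions $v\mapsto\<v,\D_i\>^2$ are invariant under parallel
transport. They are local first integrals like the function $h$ in
\ref{integral}, and each of them ceases to be invariant in the ends of one type.
For an analytic metric, \ref{berger}.1 forbids this.
}
\end{rem}

\begin{thebibliography}{BBE85}
\addcontentsline{toc}{section}{Bibliography}

\bibitem[Ad62]{Adams}
J.\ F.\ Adams,
{\em Vector fields on spheres,}
Ann.\ Math.\ 75 (1962), 603--632.

\bibitem[Ba85]{Ba85}
W.\ Ballmann,
{\em Nonpositively curved manifolds of higher rank,}
Ann.\ Math.\ 122 (1985), 597--609.

\bibitem[BB00]{BB}
W.\ Ballmann and M.\ Brin,
{\em Rank rigidity of Euclidean polyhedra,}
Amer.\ J.\ Math.\ 122 (2000), 873--885.

\bibitem[BBE85]{BBE}
W.\ Ballmann, M.\ Brin and P.\ Eberlein,
{\em Structure of manifolds of nonpositive curvature I,}
Ann.\ Math.\ 122 (1985), 171--203.

\bibitem[BGS85]{BGS}
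W.\ Ballmann, M.\ Gromov and V.\ Schroeder,
{\em Manifolds of nonpositive curvature,}
Birkh\"auser 1985.

\bibitem[Be55]{Berger}
M.\ Berger,
{\em Sur les groupes d'holonomie homog\`ene des vari\'et\'es \`a connexion
affine et des vari\'et\'es riemanniennes,}
Bull.\ Soc.\ Math.\ France 83 (1955), 279--330.

\bibitem[BeS18]{BeSch}
R.\ Bettiol and B.\ Schmidt,
{\em Three-manifolds with many flat planes,}
Trans.\ Amer.\ Math.\ Soc.\ 370 (2018), 669--693.

\bibitem[BO69]{BO}
R.\ Bishop and B.\ O'Neill,
{\em Manifolds of negative curvature,}
Trans.\ Amer.\ Math.\ Soc.\ 145 (1969), 1--49.

\bibitem[BH99]{BH}
M.\ Bridson and A.\ Haefliger,
{\em Metric spaces of non-positive curvature,}
Springer 1999.

\bibitem[BuS87]{BuSp}
K.\ Burns and R.\ Spatzier,
{\em Manifolds of nonpositive curvature and their buildings,}
Publ.\ Math.\ IHES 65 (1987), 35--59.

\bibitem[Co02]{Connell}
C.\ Connell,
{\em A characterization of homogeneous spaces with positive hyperbolic rank,}
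Geom.\ Dedicata 93 (2002), 205--233.

\bibitem[DK81]{DK}
D.\ DeTurck and J.\ Kazdan,
{\em Some regularity theorems in Riemannian geometry,}
Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 14 (1981), 249--260.

\bibitem[DM96]{DM}
L.\ van den Dries and C.\ Miller,
{\em Geometric categories and o-minimal structures,}
Duke Math.\ J.\ 84 (1996), 497--540.

\bibitem[EH90]{EH}
P.\ Eberlein and J.\ Heber,
{\em A differential geometric characterization of symmetric spaces of higher
rank,}
Publ.\ Math.\ IHES 71 (1990), 33--44.

\bibitem[Fe70]{Ferus}
D.\ Ferus,
{\em Totally geodesic foliations,}
Math.\ Ann.\ 188 (1970), 313--316.

\bibitem[Gr78]{Gromov}
M.\ Gromov,
{\em Manifolds of negative curvature,}
J.\ Differential Geom.\ 13 (1978), 223--230.

\bibitem[He93]{Heber}
J.\ Heber,
{\em On the geometric rank of homogeneous spaces of nonpositive curvature,}
Invent.\ Math.\ 112 (1993), 151--170.

\bibitem[KN63]{KN}
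S.\ Kobayashi and K.\ Nomizu,
{\em Foundations of differential geometry I,}
Interscience 1963.

\bibitem[Le00]{Leeb}
B.\ Leeb,
{\em A characterization of irreducible symmetric spaces and Euclidean buildings
of higher rank by their asymptotic geometry,}
Bonner Math.\ Schriften 326 (2000).

\bibitem[Si62]{Simons}
J.\ Simons,
{\em On the transitivity of holonomy systems,}
Ann.\ Math.\ 76 (1962), 213--234.

\bibitem[SS90]{SS}
R.\ Spatzier and M.\ Strake,
{\em Some examples of higher rank manifolds of nonnegative curvature,}
Comment.\ Math.\ Helv.\ 65 (1990), 299--317.

\bibitem[St22]{Stadler}
S.\ Stadler,
{\em CAT(0) spaces of higher rank I,}
arXiv:2212.07082.

\bibitem[Wa11]{Watkins}
J.\ Watkins,
{\em The higher rank rigidity theorem for manifolds with no focal points,}
arXiv:1111.5428.

\end{thebibliography}
\end{document}
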